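\documentclass[12pt,letterpaper,reqno]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\bx}{\mathbf x}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cX}{\mathcal X}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Av}{\operatorname{Av}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\defeq}{\stackrel{\rm{def}}{=}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Blow-up or resolution for 4D ZK]{Blow-up or soliton resolution for large solutions\\ of the 4D Zakharov-Kuznetsov equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

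\begin{document}

\begin{abstract}
The Zakharov-Kuznetsov (ZK) equation with its original quadratic nonlinearity is $L^2$-critical in four dimensions. We prove that every $H^1$ solution with negative energy blows up in finite or infinite time, in the sense that its gradient is unbounded. There is no restriction on the mass and no assumption of symmetry or decay. We also prove that every solution which stays bounded resolves, along a set of times of density one, into finitely many ground states in each region $x>\beta t$. The proof has three steps. First, bounded solutions are averaged to recurrent ones. Second, a recurrent solution with nonpositive energy is shown to travel to the right. This uses a transverse virial estimate, which becomes available once an almost positive linear wave has confined the solution to few field lines. Third, a Liouville theorem for solutions of any size, proved by analytic continuation along the complex characteristic variety, identifies such a solution as a solitary wave. No spectral property and no numerical computation is used.
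\end{abstract}

\maketitle

\section{Introduction}

This paper concerns large real-valued solutions of the generalized Zakharov-Kuznetsov equation
\begin{equation}\label{gZK}
\partial_tu+\partial_x(\Delta u+u^p)=0,\qquad \bx=(x,y)\in\R\times\R^{N-1}.
\end{equation}
For $N=1$ this is the generalized KdV equation. Zakharov \& Kuznetsov \cite{ZK} introduced the case $p=2$ as a model for ion-acoustic waves in a magnetized plasma. The magnetic field points along the $x$-axis, so we call the lines $y=\mathrm{const}$ \emph{field lines}.

The scaling of \eqref{gZK} preserves the $L^2$ norm when $p=1+4/N$. For integer $p$ this leaves three equations, $(N,p)=(1,5)$, $(2,3)$ and $(4,2)$. We study the last one,
\begin{equation}\label{ZK}
\partial_tu+\partial_x(\Delta u+u^2)=0,\qquad (x,y)\in\R\times\R^3 .
\end{equation}
By Herr \& Kinoshita \cite{HK}, data in $H^1$ give a solution on a maximal interval $[0,T^*)$, and $\|\nabla u(t)\|_{L^2}\to\infty$ as $t\nearrow T^*$ if $T^*$ is finite. The mass and energy
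$$
M(u)=\int u^2,\qquad E(u)=\int e(u),\quad\text{where}\quad e(u)=\tfrac12|\nabla u|^2-\tfrac13u^3,
$$
are conserved. Let $Q$ be the positive radial $H^1$ solution of $-\Delta Q+Q=Q^2$, and put $Q_c(\bx)=cQ(\sqrt c\,\bx)$. The solitary waves $Q_c(x-ct,y)$, $c>0$, have mass $M(Q)$ and energy zero. Solutions of smaller mass are global and bounded by Weinstein's inequality \cite{W}.

For the $L^2$-critical Schr\"odinger equation, Glassey's identity \cite{Gl} shows that negative energy solutions of finite variance blow up, whatever their size. No such identity is known for \eqref{gZK}. Merle \cite{Me}, using the Liouville theorem of Martel \& Merle \cite{MM1}, proved blow-up in finite or infinite time for $(N,p)=(1,5)$ when the energy is negative and the mass is slightly above that of the ground state. Finite time blow-up and its description followed in \cite{MM2,MMR}. Farah, Holmer, Roudenko \& Yang \cite{FHRY} proved the analogue of Merle's theorem for $(N,p)=(2,3)$. Chen, Lan \& Yuan \cite{CLY} and Bozgan, Ghoul, Masmoudi \& Yang \cite{BGMY} then classified the dynamics of that equation near the ground state, including finite time blow-up, for data decaying on the right.

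All these arguments linearize around the ground state, as do the asymptotic stability theorems of \cite{CMPS,FHRY2}. Those with $N\ge2$ also rest on a numerically verified spectral property, see \cite{HR}. For large solutions, local decay estimates were proved in \cite{MMPP}. Klein, Roudenko \& Stoilov \cite{KRS} conjecture that negative energy forces blow-up for localized single-peak data of any size when $N=3$, $p=7/3$, and give a formal analysis of blow-up for \eqref{ZK}. We know of no rigorous blow-up result for \eqref{ZK} in the literature.

Our main result removes the restriction on the mass.

\begin{theorem}[main theorem]\label{T:main}
Every $H^1$ solution of \eqref{ZK} with $E(u)<0$ satisfies
$$\limsup_{t\nearrow T^*}\|\nabla u(t)\|_{L^2}=\infty.$$
More precisely, given $K,e_0>0$, there is $T<\infty$ such that no solution with $E(u)\le -e_0$ obeys $\|u(t)\|_{H^1}\le K$ throughout an interval of length $T$.
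\end{theorem}

The second result describes all the solutions that do not blow up.

\begin{theorem}[soliton resolution]\label{T:res}
Let $u$ be a solution of \eqref{ZK} which is bounded in $H^1$ on $[0,\infty)$. There is a set $\mathcal G\subset[0,\infty)$ of density one with the following property. Let $\beta>0$ and $t_k\in\mathcal G$, $t_k\to\infty$. After passing to a subsequence, there are an integer $0\le n\le M(u)/M(Q)$, speeds $c_1,\dots,c_n>0$, and points $\bx_{j,k}$ with $|\bx_{i,k}-\bx_{j,k}|\to\infty$ for $i\ne j$, such that
$$
\Big\|\nabla\Big(u(t_k)-\sum_{j=1}^nQ_{c_j}(\cdot-\bx_{j,k})\Big)\Big\|_{L^2(x>\beta t_k)}\to0 .
$$
\end{theorem}

Several questions are left open. We do not prove that $T^*$ is finite in Theorem \ref{T:main}. When $T^*=\infty$ we obtain an upper limit, whereas \cite{Me,FHRY} obtain a limit near the threshold mass. Theorem \ref{T:res} omits a set of times of density zero, and $n$ and $c_j$ may depend on the sequence. Finally, Lemma \ref{L:angle} uses the four-dimensional decay rate, so the proof does not cover $N=2,3$.

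Both theorems follow from a study of the following class. A nonzero solution $v$, bounded in $H^1$ on all of $\R$, is called \emph{coherent} if it has these two properties.
\begin{itemize}
\item[(C1)] For each $\delta>0$ there is a compact set $\mathcal C\subset H^1$ such that the times at which $v(t)$ is a translate of an element of $\mathcal C$ have lower density at least $1-\delta$, both in $(0,\infty)$ and in $(-\infty,0)$.
\item[(C2)] Each of the averages $\frac1T\int_0^T\int\partial_iv\,\partial_jv\,d\bx\,dt$ converges, to the same limit, as $T\to+\infty$ and as $T\to-\infty$.
\end{itemize}
We write $\Av$ for such a limiting time average.

\begin{proposition}[reduction to a coherent solution]\label{P:red}
If Theorem \ref{T:main} fails, then there is a coherent solution with negative energy.
\end{proposition}

\begin{proposition}[direction and speed]\label{P:speed}
For each coherent solution $v$ there is $c\in\R$ such that
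\begin{equation}\label{E:speed}
cM(v)\ge\tfrac12\Av\|\nabla v\|_{L^2}^2-7E(v)
\end{equation}
and, for every $\epsilon>0$,
\begin{equation}\label{E:loc}
\lim_{t\to\pm\infty}\int_{|(x-ct,y)|\ge\epsilon|t|}v^2(t)\,d\bx=0 .
\end{equation}
\end{proposition}

\begin{proposition}[nonlinear Liouville property for large solutions]\label{P:liou}
A nonzero solution which is bounded in $H^1$ on $\R$ and satisfies \eqref{E:loc} with $c>0$ is a translate of $Q_c(x-ct,y)$.
\end{proposition}

By (C1) and conservation of mass, $\Av\|\nabla v\|_{L^2}^2>0$. Thus $E(v)\le0$ forces $c>0$, and $c>0$ forces $v$ to be a solitary wave, which has zero energy. This gives the next statement, which together with Prop.~\ref{P:red} proves Theorem \ref{T:main}.

\begin{corollary}\label{C:coh}
Every coherent solution satisfies $E(v)\ge0$ and $cE(v)\le0$. If $E(v)=0$, it is a solitary wave.
\end{corollary}

\subsection{Outline}
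The scheme of reducing blow-up to a Liouville theorem is that of \cite{Me,MM1,FHRY}. Since a large solution need not be close to $Q$, each step needs a different proof.

In \S\ref{S:avg} we average a bounded solution over time and space translations and apply the ergodic theorem. The passage to a finite measure on translation classes is the Palm construction from the theory of stationary random measures \cite{Mec}.

The sign of the energy does not determine the sign of the mass flux. The missing information is a virial inequality in the variables $y$, of the kind used for the Kadomtsev-Petviashvili equation in \cite{TF,Sa}. Its functional, $\int y_1\,u\,\partial_{y_1}\partial_x^{-1}u$, is unbounded for two reasons: the solution may drift in $y$, and $\partial_x^{-1}$ is singular. In \S\ref{S:pin} we control the drift. A coherent solution does not radiate, so the nonnegative function $v^2$ is orthogonal to linear waves. We construct a linear wave that is almost positive, and deduce that in time $T$ the solution visits a set of values of $y_1$ of measure $O(T^{1-\kappa})$. In \S\ref{S:vir} the double Duhamel argument of \cite{CKSTT,Tao} shows that $\partial_x^{-1}$ costs little enough for this to suffice. The sign of $u^2$ was exploited, in a different way, by Mu\~noz \& Ponce \cite{MP} and in \cite{MMPP}.

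Prop.~\ref{P:liou} is proved in \S\S\ref{S:mon}--\ref{S:carl}. Monotonicity in oblique directions, as in \cite{CMPS,FHRY}, gives exponential decay. The spatial Laplace transform of $v$ can then be singular only along complex hypersurfaces, one for each time frequency. All of them are connected to real frequencies, where there is no singularity, except for the quadric that carries the tail of a solitary wave. Positivity of $v^2$ shows that this last singularity is a simple pole, which disappears from the differences $v(t+\tau)-v(t)$ in the moving frame. These differences therefore decay faster than any exponential, and they vanish by a Carleman estimate. The linear models for this argument are the Rellich-type theorems of H\"ormander \cite{Ho} and Kuchment \& Vainberg \cite{KV}, which use irreducibility of the characteristic variety, and the method of Froese \& Herbst \cite{FH}.

Theorem \ref{T:res} is deduced from Corollary \ref{C:coh} in \S\ref{S:res}.

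\section{Notation}

The variables dual to $(x,y)$ are $(\xi,\eta)$. We write $U(t)=e^{-t\partial_x\Delta}$, $\tau_\bx f=f(\cdot+\bx)$, $\la s\ra=(1+|s|^2)^{1/2}$ and $\square=[0,1]^4$. The $L^2$ inner product is $\la f,g\ra$.

Throughout, $K$ bounds the $H^1$ norm of the solutions under discussion, and implicit constants may depend on it. We let $\cB$ be the closed ball of radius $K$ in $H^1$, with the weak topology. It is a compact metrizable space. For a function $G$ on $\cB$ we put
$$\overline G(f)\defeq\int G(\tau_\bx f)\,d\bx.$$
We use the three functions
$$
G_M(f)=\int_\square f^2,\qquad G_E(f)=\int_\square e(f),\qquad G_D(f)=\int_\square d(f),
$$
where
$$
d(f)=\tfrac12|\nabla^2f|^2+|\nabla f_x|^2-2ff_x^2+f^2\Delta f+\tfrac12f^4,
$$
and $G_D(f)=+\infty$ if $f\notin H^2(\square)$. Thus $\overline{G_M}=M$ and $\overline{G_E}=E$. We set $D=\overline{G_D}$.

\section{Local theory, local conservation laws and the ground state}

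Herr \& Kinoshita \cite[Theorems 1.1 and 3.1]{HK} prove that for each $s>0$ there are $b\in(\frac12,1)$ and $b'\in(b-1,0)$ with
$$\|\partial_x(uv)\|_{X^{s,b'}}\lesssim\|u\|_{X^{s,b}}\|v\|_{X^{s,b}},$$
so that \eqref{ZK} is locally well-posed in $H^s(\R^4)$. We record the standard consequences of the case $s=1$.

The flow $S_t$ is defined on $\cB$ for $|t|\le t_K$ and is Lipschitz in the $H^1$ norm. It is weakly continuous, because a weak limit of solutions bounded in $X^{1,b}$ is a solution in that class. By the Leibniz rule it preserves $H^m$ for integers $m\ge1$, so identities may be justified by smooth approximation. Applying the Lipschitz bound to $u$ and its translates gives
\begin{equation}\label{E:pers}
\|u(t)\|_{H^{7/4}}\lesssim\|u(t')\|_{H^{7/4}},\qquad |t-t'|\le1 .
\end{equation}

For smooth $\phi(\bx)$, bounded together with its derivatives,
\begin{equation}\label{E:mass}
\frac d{dt}\int\phi u^2=\int\nabla\phi\cdot J(u)+\int u^2\Delta\phi_x,\qquad J(u)=-2u_x\nabla u+\big(\tfrac43u^3-|\nabla u|^2\big)e_1 .
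\end{equation}
We also use the Gagliardo-Nirenberg inequality
\begin{equation}\label{E:GN}
\int_\square|f|^3\lesssim\|f\|_{L^2(\square)}\|f\|_{H^1(\square)}^2 .
\end{equation}

Call $G:\cB\to(-\infty,\infty]$ \emph{admissible} if it is lower semicontinuous and, for each $\epsilon>0$, $G\ge-\epsilon G_M$ wherever $G_M$ is sufficiently small. Such a function satisfies $G\ge-CG_M$ on all of $\cB$.

\begin{lemma}[energy flux]\label{L:flux}
The functions $G_E$ and $G_D$ are admissible, and
\begin{equation}\label{E:coer}
G_D(f)\ge\tfrac14\|\nabla^2f\|^2_{L^2(\square)}-CG_M(f).
\end{equation}
Let $0\le\chi\in C_c^\infty(\R)$ and $\phi'(x)=\int_{x-1}^x\chi$. A solution with values in $\cB$ satisfies
\begin{equation}\label{E:flux}
\Big[\int\phi\, e(u)\Big]_{t_0}^{t_1}+\int_{t_0}^{t_1}\!\!\int\chi(x)\,G_D(\tau_\bx u)\,d\bx\,dt\le\frac12\int_{t_0}^{t_1}\!\!\int\phi'''|\nabla u|^2,
\end{equation}
with equality for $H^2$ solutions. In particular, uniformly in $t_0$ and $x_0$,
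\begin{equation}\label{E:kato}
\int_{t_0}^{t_0+1}\!\!\int_{|x-x_0|\le1}|\nabla^2u|^2\lesssim1 .
\end{equation}
\end{lemma}

\begin{proof}
For $G_E$ use \eqref{E:GN} and Rellich's theorem. With all norms taken on $\square$, the two cubic terms in $G_D$ are bounded both by $C\|f\|_{L^2}\|f\|_{H^2}^2$ and by $C\|f\|_{H^1}^2\|f\|_{H^2}$. The first bound for small $G_M$, and the second otherwise, give the required lower bounds. Along a weakly convergent sequence on which $G_D$ is bounded, the $H^2(\square)$ norms are therefore bounded, and the cubic terms converge. Hence $G_D$ is lower semicontinuous.

For smooth $u$, put $w=\Delta u+u^2$. Then $\partial_te(u)=\operatorname{div}(u_t\nabla u)+\frac12\partial_x(w^2)$, and integration by parts yields
$$\frac d{dt}\int\phi\,e(u)=\int\phi'(w_xu_x-\tfrac12w^2)=-\int\phi'd(u)+\frac12\int\phi'''|\nabla u|^2.$$
This is \eqref{E:flux} with equality. It passes to $H^2$ solutions by approximation, and to $H^1$ solutions as an inequality by Fatou's lemma. Finally \eqref{E:kato} follows from \eqref{E:coer} and \eqref{E:flux}.
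\end{proof}

A nonzero $H^1$ solution of $-\Delta f+f=f^2$ equals $(1-\Delta)^{-1}f^2$, so it is positive. By \cite{GNN,Kw} it is a translate of $Q$. The Pohozaev identities give $E(Q)=0$.

\section{Bounded solutions average to coherent solutions}\label{S:avg}

Let $u_k$ be nonzero solutions on $[0,T_k]$ with values in $\cB$, where $T_k\to\infty$. Let $\chi\ge0$ be a bounded Lipschitz function on $\R$, and define
\begin{equation}\label{E:mk}
\fm_k(G)=\frac1{T_k}\int_0^{T_k}\!\!\int\chi(x/T_k)\,G(\tau_\bx u_k(t))\,d\bx\,dt .
\end{equation}

\begin{lemma}[averaging]\label{L:avg}
After passing to a subsequence, there is a Borel measure $\nu$ on $\cB\setminus\{0\}$ with $\nu(M)<\infty$ and the following properties.
\begin{enumerate}
\item We have $\fm_k(G)\to\nu(\overline G)$ for $G\in C_c(\cB\setminus\{0\})$, and $\nu(\overline G)\le\liminf\fm_k(G)$ for admissible $G$.
\item The restriction of $\nu$ to translation invariant Borel sets is preserved by the flow.
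\item For $\nu$-almost every $f$, the solution with data $f$ is coherent.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\varrho$ be a Gaussian of integral one. The continuous function $f\mapsto\int\varrho f^2$ has a positive lower bound on each compact subset of $\cB\setminus\{0\}$. Hence
\begin{equation}\label{E:Gbar}
\sup_{\cB}\overline{|G|}<\infty\quad\text{for }G\in C_c(\cB\setminus\{0\}),
\end{equation}
and a subsequence of the measures $\fm_k$ converges vaguely to a Radon measure $\fm$. If $G$ is admissible and $\epsilon>0$, then $G+\epsilon G_M$ becomes nonnegative after adding an element of $C_c(\cB\setminus\{0\})$. Since $\fm_k(G_M)\lesssim1$, it follows that $\fm(G)\le\liminf\fm_k(G)$.

By \eqref{E:Gbar}, a fixed translation in $\bx$ or $t$ changes \eqref{E:mk} by $O(1/T_k)$ when $G$ is continuous and vanishes near $0$. The same holds for such functions on a larger ball, containing $S_t\cB$ for $|t|\le t_K$. As $S_t$ is weakly continuous, $\fm$ is invariant under translations and under $S_t$. In particular, $\fm$-almost every $f$ generates a solution which stays in $\cB$ for all $t\in\R$.

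Put $q(f)=M(f)^{-1}\int\varrho f^2$, so that $\overline q=1$, and let $d\nu=q\,d\fm$. For Borel $G\ge0$, translation invariance gives
$$\nu(\overline G)=\fm(q\overline G)=\fm(\overline qG)=\fm(G).$$
This proves (1) and $\nu(M)<\infty$. If $F\ge0$ is translation invariant, then $F\circ S_t=\overline{(qF)\circ S_t}$. Therefore $\nu(F\circ S_t)=\fm(qF)=\nu(F)$, which is (2).

The measure $\nu$ is finite on each invariant set $\{M\ge\epsilon\}$. The weak and strong Borel sets of $H^1$ coincide, so $\nu$ is carried there by an increasing union of strongly compact sets $\mathcal C_j$. Apply Birkhoff's theorem to the indicator of the set of translates of elements of $\mathcal C_j$. The resulting densities, forward and backward in time, increase to $1$ almost everywhere as $j\to\infty$. This is (C1). Birkhoff's theorem for $\int\partial_if\,\partial_jf$ gives (C2).
\end{proof}

\begin{proof}[Proof of Prop.~\ref{P:red}]
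The second assertion of Theorem \ref{T:main} implies the first. If the second fails, there are $u_k$ as above with $E(u_k)\le-e_0$. With $\chi=1$ we obtain $\nu(E)\le\liminf\fm_k(G_E)\le-e_0$. Now use Lemma \ref{L:avg}\,(3).
\end{proof}

\section{A coherent solution visits few field lines,\\ via an almost positive linear wave}\label{S:pin}

In this section and the next, $v$ is a coherent solution. A \emph{test wave} is a function $\Phi(t)=U(t)\Phi(0)$, where $\Phi(0)$ is Schwartz and $|\xi|$ is bounded above and away from zero on the support of its Fourier transform.

\begin{lemma}[no radiation]\label{L:norad}
For every test wave $\Phi$ and every $t$,
\begin{equation}\label{E:duh}
\la v(t),\Phi(t)\ra=\int_{-\infty}^t\la v^2,\Phi_x\ra\,ds=-\int_t^\infty\la v^2,\Phi_x\ra\,ds .
\end{equation}
Consequently $\int_\R\int v^2\Phi\,d\bx\,dt=0$.
\end{lemma}

\begin{proof}
For fixed $\xi$, $U(t)$ is a Schr\"odinger group in $y\in\R^3$. Hence $\Phi$ and $\Phi_x$ are $O(|t|^{-3/2})$ in $L^\infty$. Since $\Phi$ is bounded in $L^2$, (C1) gives $\la v,\Phi\ra\to0$ along sequences tending to $\pm\infty$. Integrating $\frac d{dt}\la v,\Phi\ra=\la v^2,\Phi_x\ra$ proves \eqref{E:duh}. For the last claim, apply \eqref{E:duh} to $\partial_x^{-1}\Phi$.
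\end{proof}

A test wave has mean zero in $x$ and cannot be positive. However, every function of $y$ alone solves the linear equation. We now cut off such a function very slowly in $x$.

\begin{lemma}[an almost positive test wave]\label{L:wave}
There are $\delta,c_0,C>0$ such that for all large $\lambda$ some real test wave $\Psi$ satisfies
$$
\Psi\ge c_0\mathbf 1_{\{|t|\le1,\,|\bx|\le2\}}-C\lambda^{-\delta}\la y\ra^{-13/12},\qquad |\Psi|\le C\lambda^6|t|^{-3/2}.
$$
\end{lemma}

\begin{proof}
Fix a real $\chi\in C_c^\infty(1,2)$ with $\int\chi=1$. For $\ell\ge r\ge1$ put $X=x/\ell$, $Y=y/r$, $\tau=t/(\ell r^2)$, and
$$
\Phi_{\ell,r}=\Re\int\chi(\sigma)\,e^{i\sigma X+i\sigma^3\tau r^2/\ell^2}\,(1-4i\sigma\tau)^{-3/2}\exp\Big(\frac{-|Y|^2}{1-4i\sigma\tau}\Big)\,d\sigma .
$$
This is a test wave, with $\xi=\pm\sigma/\ell$. Estimating the integral directly, and also after one integration by parts against $e^{i\sigma X}$, we find
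\begin{equation}\label{E:Phi1}
|\Phi_{\ell,r}|\lesssim\la\tau\ra^{-3/2}e^{-c|Y|^2/\la\tau\ra^2}\min\Big(1,\frac{\la\tau\ra}{|X|}\Big)\lesssim\la Y\ra^{-4/3}(1+|X|+|\tau|)^{-1/6}.
\end{equation}
When $|X|+|\tau|\le1$, the mean value theorem gives
\begin{equation}\label{E:Phi2}
|\Phi_{\ell,r}-e^{-|Y|^2}|\lesssim\la Y\ra^{-4/3}(|X|+|\tau|).
\end{equation}

Let $0<\delta\le\frac1{12}$, $1\le r\le\lambda$, and $L_r=\lambda+|x|+|t|/r^2$. For $\lambda\le\ell\le L_r$ we use \eqref{E:Phi1}, noting that $1+|X|+|\tau|\ge L_r/\ell$. For $\ell\ge L_r$ we use \eqref{E:Phi2}, noting that $|X|+|\tau|\le L_r/\ell$. This yields
$$
\Psi_r\defeq\delta\int_\lambda^\infty\Big(\frac\lambda\ell\Big)^\delta\Phi_{\ell,r}\,\frac{d\ell}\ell=\Big(\frac\lambda{L_r}\Big)^\delta\Big(e^{-|y/r|^2}+O\big(\delta\la y/r\ra^{-4/3}\big)\Big),
$$
with an absolute implicit constant. Set
$$\Psi^\infty=\int_1^\lambda r^{-7/6}\,\Psi_r\,\frac{dr}r,\qquad \rho=\la y\ra.$$
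We have $\la y/r\ra^{-1}\lesssim\min(1,r/\rho)$ and $L_r\ge L_\rho\min(1,\rho/r)^2$. So the error terms contribute to $\Psi^\infty$ at most
$$
C\delta\Big(\frac\lambda{L_\rho}\Big)^\delta\rho^{-7/6}\int_0^\infty s^{-7/6}\min(s^{4/3},s^{1/6})\,\frac{ds}s\lesssim\delta\Big(\frac\lambda{L_\rho}\Big)^\delta\rho^{-7/6}.
$$
The main terms are nonnegative. If $\rho\le\lambda/2$, those with $\rho\le r\le2\rho$ contribute at least $c(\lambda/L_\rho)^\delta\rho^{-7/6}$. We fix $\delta$ small enough to absorb the errors. Then $\Psi^\infty>0$ for $\rho\le\lambda/2$, and $\Psi^\infty\ge c_0$ for $|t|\le1$, $|\bx|\le2$. For $\rho>\lambda/2$ we still have
$$\Psi^\infty\ge-C\rho^{-7/6}\ge-C'\lambda^{-\delta}\rho^{-13/12}.$$

Define $\Psi$ by the same formulas, with $\ell$ restricted to $[\lambda,\lambda^2]$. It is a test wave. By \eqref{E:Phi1}, $|\Psi-\Psi^\infty|\lesssim\lambda^{-\delta}\rho^{-7/6}$. Also $|\Psi|\lesssim\lambda^6|t|^{-3/2}$, because $\ell r^2\le\lambda^4$.
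\end{proof}

\begin{lemma}[few field lines]\label{L:pin}
There is $\kappa>0$ such that for each $0<\epsilon<1$ and all large $T$ there is a smooth function $a(y_1)$ with
\begin{equation}\label{E:a}
0\le a'\le1,\qquad|a'''|\lesssim\epsilon,\qquad R\defeq1+\|a\|_{L^\infty}\le C_\epsilon T^{1-\kappa},
\end{equation}
and these functions satisfy
\begin{equation}\label{E:a2}
\lim_{\epsilon\to0}\limsup_{T\to\infty}\frac1T\int_0^T\!\!\int(1-a')\big(|\nabla v|^2+|v|^3\big)=0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\Omega(f)$ be the set of $\bx$ with $\|f\|_{L^2(B(\bx,1))}\ge\epsilon$. Let $Z$ be the projection of $\bigcup_{0\le t\le T}\Omega(v(t))$ onto the $y_1$-axis. Put
$$
\mu(s)=\int_{-T}^{2T}\!\!\int\la y_1-s\ra^{-13/12}\,v^2\,d\bx\,dt,\qquad\text{so that}\quad\int\mu\,ds\lesssim T .
$$
Suppose $\bx^0\in\Omega(v(t_0))$ with $0\le t_0\le T$. By \eqref{E:mass}, the integral of $v^2$ over $|t-t_0|\le1$, $|\bx-\bx^0|\le2$ is at least $c\epsilon^4$. Take $\lambda=T^{1/13}$ and apply Lemma \ref{L:norad} to $\Psi(t-t_0,\bx-\bx^0)$. We use the first bound of Lemma \ref{L:wave} for $|t-t_0|\le T$ and the second elsewhere. The result is
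$$
\epsilon^4\lesssim\lambda^{-\delta}\mu(y_1^0)+T^{-1/26}.
$$
So for large $T$ we have $\mu\gtrsim\epsilon^4T^\kappa$ on $Z+(-1,1)$, where $\kappa=\delta/13$. By Chebyshev's inequality this set has measure at most $C_\epsilon T^{1-\kappa}$. The same then holds for $Z+(-1/\epsilon,1/\epsilon)$, with a larger $C_\epsilon$. Let $a'$ be the indicator of the latter set, mollified at scale $1/\epsilon$, and take $a(0)=0$. Then \eqref{E:a} holds and $a'=1$ on $Z$.

As $\epsilon\to0$, the integral of $|\nabla f|^2+|f|^3$ over the complement of $\Omega(f)$ tends to zero, uniformly for $f$ in a compact subset of $H^1$. With (C1) this gives \eqref{E:a2}.
\end{proof}

\section{The transverse virial estimate,\\ completion of the proof of Proposition \ref{P:speed}}\label{S:vir}

For dyadic $\ell$ and $r$, let $P_{\ell,r}$ be the product of the Littlewood-Paley projections to $|\xi|\sim1/\ell$ and $|\eta|\sim1/r$. Given large $T$ and $\Theta$, put
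$$
S=T^4,\qquad f(t)=U(t+S)v(-S),\qquad P_*=\sum_{1\le\ell\le T^2}\ \sum_{r\le\ell/\Theta}P_{\ell,r},\qquad z=v-P_*f .
$$
Thus $z$ is obtained from $v$ by removing the old waves whose frequencies are nearly transverse, and
\begin{equation}\label{E:z}
z_t+\partial_x(\Delta z+v^2)=0.
\end{equation}
Let $z_\ell$ be the sharp restriction of $z$ to the frequencies $\frac1{2\ell}<|\xi|\le\frac1\ell$.

\begin{lemma}[low frequencies in $x$]\label{L:angle}
For $0\le t\le T$, $1\le\ell\le T^2/4$ and $s\in\{\frac12,1\}$,
\begin{gather}
\|P_*f\|_{L^\infty}+\|\nabla_yP_*f\|_{L^\infty}\lesssim T^{-2},\label{E:old}\\
\||\nabla_y|^sz_\ell\|_{L^2}\le C_\Theta\,\ell^{-1/2}\log T.\label{E:new}
\end{gather}
\end{lemma}

\begin{proof}
In the variables $(\sigma,\theta)=(\ell\xi,r\eta)$, the phase of $U(t)$ is $t/(\ell r^2)$ times $\sigma|\theta|^2+(r/\ell)^2\sigma^3$. The Hessian determinant of this function is $16\sigma^2(3(r/\ell)^2\sigma^2-|\theta|^2)$. It is bounded away from zero when $|\sigma|\sim|\theta|\sim1$ and $r\le\ell/\Theta$. By stationary phase, $U(t)$ localized to these frequencies maps $L^1$ to $L^\infty$ with norm
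\begin{equation}\label{E:disp}
\lesssim\ell^{-1}r^{-3}\la t/(\ell r^2)\ra^{-2}.
\end{equation}
Since $v^2$ is bounded in $W^{1,1}$, we have $\|\partial_xP_{\ell,r}v^2\|_{L^1}\lesssim\ell^{-1}\min(1,r)$.

For fixed $t$ let $h(t')=U(t-t')\partial_xP_{\ell,r}v^2(t')$. By \eqref{E:duh} and Duhamel's formula,
$$
P_{\ell,r}f(t)=-\int_{-\infty}^{-S}h\,dt',\qquad P_{\ell,r}(v-f)(t)=-\int_{-S}^th\,dt'=\int_{\R\setminus[-S,t]}h\,dt',
$$
where the integrals converge in $L^\infty$. The first formula and \eqref{E:disp} give
$$\|P_{\ell,r}f\|_{L^\infty}+r\|\nabla_yP_{\ell,r}f\|_{L^\infty}\lesssim r\min(1,r)/S.$$
Summing proves \eqref{E:old}. Pairing the two expressions for $P_{\ell,r}(v-f)$ gives
\begin{align*}
\|P_{\ell,r}(v-f)\|_{L^2}^2&\lesssim\frac{\min(1,r)^2}{\ell^3r^3}\int_{-S}^t\int_{\R\setminus[-S,t]}\Big\la\frac{t'-t''}{\ell r^2}\Big\ra^{-2}dt''\,dt'\\
&\lesssim\frac r\ell\min(1,r)^2\log\Big(2+\frac S{r^2}\Big).
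\end{align*}
After multiplication by $r^{-2s}$, the sum over $r\le T^2$ is $O(\ell^{-1}\log^2T)$. This bounds the first term in $z=P_*(v-f)+(1-P_*)v$. On the frequency support of $z_\ell$, the second term has $|\eta|\lesssim\Theta/\ell$, so it also satisfies \eqref{E:new}.
\end{proof}

\begin{lemma}[transverse virial estimate]\label{L:vir}
For $j=1,2,3$,
$$
\Av\int v_xv_{y_j}=0,\qquad\Av\int v_{y_j}^2\ge\frac16\Av\int v^3 .
$$
\end{lemma}

\begin{proof}
The last average exists by (C2) and conservation of energy. We may take $j=1$. Let $a$ be given by Lemma \ref{L:pin}. By \eqref{E:mass},
$$\int_0^T\!\!\int a'v_xv_{y_1}=-\tfrac12\Big[\int av^2\Big]_0^T=o(T).$$
Together with \eqref{E:a2}, this proves the first claim.

For the second, fix $\epsilon$. By (C1), we can let $T\to\infty$ along a sequence for which $v(-T^4)$ is precompact in $H^1$ modulo translations. The symbol of $P_*$ is supported in $|\xi|\lesssim|\eta|/\Theta$. Hence we can fix $\Theta$ so that $\|\nabla P_*f\|_{L^2}\le\epsilon$ along this sequence.

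Let $P_0$ be the sharp projection to $|\xi|\le1/T$, and put
$$
w=(1-P_0)z,\qquad A=a\partial_{y_1}+\tfrac12a',\qquad V(t)=\la A\partial_x^{-1}w,w\ra=\la a\partial_{y_1}\partial_x^{-1}w,w\ra .
$$
The operators $A$ and $\partial_x^{-1}$ are skew-adjoint and commute. So \eqref{E:z} gives $V'=2\la Aw,\Delta w+v^2\ra$, that is,
\begin{equation}\label{E:V}
V'=-2\int a'w_{y_1}^2+\frac12\int a'''w^2+\frac13\int a'v^3-2\la A(P_*f+P_0z),v^2\ra .
\end{equation}

\smallskip\noindent\emph{Claim 1.} $V=o(T)$ uniformly on $[0,T]$.

Since $\int_{\R^3}\min(|y|,R)^2|y|^{-4}dy\lesssim R$, the difference formula for the $\dot H^{1/2}(\R^3)$ norm gives
$$\||\nabla_y|^{1/2}(ag)\|_{L^2}\lesssim R\||\nabla_y|^{1/2}g\|_{L^2}+R^{1/2}\|g\|_{L^2}.$$
Different ranges of $|\xi|$ do not interact in $V$, and $|\xi|>1$ contributes $O(R)$. By \eqref{E:new},
$$
|V|\le C_\Theta\Big(R+\sum_{1\le\ell\le T}\ell\cdot\frac{\log T}{\ell^{1/2}}\Big(\frac{R\log T}{\ell^{1/2}}+R^{1/2}\Big)\Big)\le C_\Theta'\big(R+\sqrt{RT}\big)\log^3T .
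$$
This is $o(T)$ by \eqref{E:a}.

\smallskip\noindent\emph{Claim 2.} The last term of \eqref{E:V} tends to zero uniformly on $[0,T]$.

The part involving $P_*f$ is $O(RT^{-2})$ by \eqref{E:old}. By the Sobolev inequality in $y$, $v^2$ is bounded in $L^1_xL^2_y$. So its restriction to $|\xi|\le\sigma$ has $L^2$ norm $O(\sigma^{1/2})$. The frequencies $|\xi|\le4T^{-2}$ of $P_0z$ therefore contribute $O(R/T)$. By \eqref{E:new} with $s=1$, the remaining ones contribute at most $C_\Theta(RT^{-1/2}\log T+1)T^{-1/2}$. This proves the claim.

\smallskip
Now average \eqref{E:V} over $[0,T]$, using $\|w_{y_1}\|_{L^2}\le\|v_{y_1}\|_{L^2}+\epsilon$. We obtain
$$
\frac1T\int_0^T\!\!\int\Big(2v_{y_1}^2-\frac13a'v^3\Big)\ge-C\epsilon-o(1).
$$
Let $T\to\infty$ and then $\epsilon\to0$, using \eqref{E:a2}.
\end{proof}

\begin{proof}[Proof of Prop.~\ref{P:speed}]
By Lemma \ref{L:vir}, $\Av\int J(v)=cM(v)e_1$ for some $c$. Write $X=\Av\int v_x^2$ and $Y=\Av\int|\nabla_yv|^2$. Then $\Av\int v^3=\frac32(X+Y)-3E$, so $cM=Y-X-4E$. Lemma \ref{L:vir} gives $Y\ge\frac12\Av\int v^3$, which is the same as $Y-3X\ge-6E$. Since $Y-X=\frac12(X+Y)+\frac12(Y-3X)$, we obtain \eqref{E:speed}.

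Define $\bx(t)$ by $M\bx'=\int J(v)$ and $\bx(0)=0$, so that $\bx(t)=cte_1+o(|t|)$. Put
$$I(t)=\int\phi\Big(\frac{\bx-\bx(t)}T\Big)v^2\,d\bx,\qquad\phi(\bx)=\frac{|\bx|^2}{1+|\bx|^2}.$$
By \eqref{E:mass},
$$
I'=\frac1T\int(\nabla\phi)\Big(\frac{\bx-\bx(t)}T\Big)\cdot\big(J(v)-\bx'v^2\big)\,d\bx+O(T^{-3}).
$$
This is always $O(1/T)$. The vector $J(v)-\bx'v^2$ has integral zero. At the times in (C1) it is also uniformly tight about some point, so at those times $I'=o(1/T)$ uniformly. Since $\delta$ in (C1) is arbitrary and $I(0)\to0$, we get $I(\pm T)\to0$ as $T\to\infty$. This is \eqref{E:loc}.
\end{proof}

\section{Right-moving solutions decay exponentially, via monotonicity}\label{S:mon}

We turn to Prop.~\ref{P:liou}. After scaling we may take $c=1$. Until the end of \S\ref{S:carl} we work in the moving frame, so that
\begin{equation}\label{E:mov}
v_t+\partial_x(\Delta v-v+v^2)=0,\qquad\lim_{t\to\pm\infty}\int_{|\bx|\ge\epsilon|t|}v^2=0\quad\text{for all }\epsilon>0 .
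\end{equation}
Let $\epsilon_0$ be a small absolute constant, and let $L(t)\ge0$ be the least radius for which $\|v(t)\|_{L^2(|\bx|\ge L(t))}\le\epsilon_0$. By \eqref{E:mov}, the condition
\begin{equation}\label{E:gamma}
L(t)=o(|t|^\gamma)\quad\text{as }|t|\to\infty
\end{equation}
holds with $\gamma=1$. We will later improve this to $\gamma=\frac1{16}$. Let $\cF_\gamma$ be the class of functions $h(t)$ for which all the norms $\sup_te^{-\epsilon|t|^\gamma}|h(t)|$, $\epsilon>0$, are finite.

\begin{lemma}[exponential decay]\label{L:mon}
If \eqref{E:gamma} holds for some $0<\gamma\le1$, then $\|e^{2b|\bx|}v(t)\|_{L^2\cap L^8}\in\cF_\gamma$, where $b>0$ is an absolute constant.
\end{lemma}

\begin{proof}
Let $\mathbf n$ be a unit vector with $n_1\ge\frac34$. Then $n_1|\nabla v|^2+2v_x\,\mathbf n\cdot\nabla v\ge\frac12|\nabla v|^2$. The bounded function $\phi(s)=e^{s/2}/(1+e^{(s-R)/2})$ satisfies
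$$0<\phi'\le e^{s/2},\qquad|\phi''|\le\tfrac12\phi',\qquad|\phi'''|\le\tfrac14\phi'.$$
For $I(t)=\int\phi(\mathbf n\cdot\bx+\frac14(t-t_0))v^2$, the identity \eqref{E:mass} in the moving frame gives
$$
I'\le-\int\phi'\big(\tfrac12|\nabla v|^2+\tfrac14v^2-\tfrac43|v|^3\big).
$$
By \eqref{E:GN}, unit cubes outside $|\bx|<L(t)$ contribute a nonpositive amount. Thus $I'\lesssim e^{L(t)/2+(t-t_0)/8}$. By \eqref{E:mov}, $I(t)\to0$ as $t\to-\infty$. Integrating and letting $R\to\infty$, we obtain
$$
\int e^{\mathbf n\cdot\bx/2}v^2(t_0)\,d\bx\lesssim\int_0^\infty e^{L(t_0-s)/2-s/8}\,ds .
$$
The right side belongs to $\cF_\gamma$. The symmetry $(t,\bx)\mapsto(-t,-\bx)$ gives the corresponding bound for $-\mathbf n$. Taking $\mathbf n=\frac45e_1\pm\frac35e_j$, $j=2,3,4$, we conclude that $\|e^{|\bx|/12}v\|_{L^2}\in\cF_\gamma$.

Split $v$ by a partition of unity in $x$ at unit scale, and interpolate on each piece between this bound and \eqref{E:kato}. Summing shows that $\|v\|_{L^2([t,t+1];H^{7/4})}\in\cF_\gamma$. By \eqref{E:pers} and Sobolev's inequality, $\|v(t)\|_{L^{16}}\in\cF_\gamma$. H\"older's inequality now gives the lemma with $2b=\frac1{84}$.
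\end{proof}

\section{Continuation of the Laplace transform}\label{S:cont}

Assume \eqref{E:gamma}. Let $(g,W)$ be one of the pairs
$$(v,v)\qquad\text{or}\qquad\big(v(\cdot+\tau)-v,\ v(\cdot+\tau)+v\big),$$
where $\tau$ is a fixed time shift. In both cases
\begin{equation}\label{E:g}
g_t+\partial_x(\Delta g-g+F)=0,\qquad F=Wg .
\end{equation}
For $\zeta=(\zeta_1,\zeta')=\alpha+ik\in\mathbb C^4$, write $\tilde g(t,\zeta)=\int e^{\zeta\cdot\bx}g\,d\bx$. Then
\begin{equation}\label{E:ode}
\partial_t\tilde g=P\tilde g+\zeta_1\tilde F,\qquad P(\zeta)\defeq\zeta_1(\zeta\cdot\zeta-1).
\end{equation}
We use the cylinders, tubes and quadric
$$
K_A=\{|\alpha_1|<A,\ |\alpha'|<\sqrt3A\},\qquad\cT_A=K_A+i\R^4,\qquad\cQ=\{\zeta\cdot\zeta=1\}.
$$
Write $g\in\cX_\gamma(A)$ if $\|e^{\alpha\cdot\bx}g(t)\|_{L^2}\in\cF_\gamma$ for all $\alpha\in K_A$. By Lemma \ref{L:mon}, $g\in\cX_\gamma(b)$.

Suppose that $g\in\cX_\gamma(A)$ and that, for some $A'>A$,
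\begin{equation}\label{E:F}
\|e^{\alpha\cdot\bx}F(t)\|_{L^1}\in\cF_\gamma\quad\text{for all }\alpha\in K_{A'} .
\end{equation}
By Lemma \ref{L:mon} this always holds with $A'=A+b$. Where $\Re P\ne0$, the equation \eqref{E:ode} has exactly one solution of subexponential growth:
\begin{equation}\label{E:rep}
\tilde g(t,\zeta)=\begin{cases}\ \ \zeta_1\int_{-\infty}^te^{(t-s)P}\tilde F(s,\zeta)\,ds&\text{if }\Re P<0,\\[2pt]-\zeta_1\int_t^\infty e^{(t-s)P}\tilde F(s,\zeta)\,ds&\text{if }\Re P>0.\end{cases}
\end{equation}
This formula extends $\tilde g$ holomorphically from $\cT_A$ to $\cT_A\cup(\cT_{A'}\setminus\{\Re P=0\})$. Here and below, unless $t$ is fixed, holomorphy is meant with respect to each of the norms of $\cF_\gamma$. We call a point \emph{regular} if $\tilde g$ extends holomorphically to a neighborhood of it.

The next lemma is a form of Hartogs' continuity principle.

\begin{lemma}[regularity spreads along level sets]\label{L:hart}
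Let $\mathcal O\subset\mathbb C^4$ be open, and let $H$ be a Banach-valued holomorphic function on $\mathcal O\setminus\{\Re P=0\}$. Let $\omega\in\R$ and let $\Sigma$ be a connected subset of $\mathcal O\cap\{P=i\omega,\ dP\ne0\}$. If $H$ extends holomorphically near one point of $\Sigma$, then it does so near every point of $\Sigma$.
\end{lemma}

\begin{proof}
Near a point of $\Sigma$, take coordinates $(\lambda,w)$ in a polydisc, with $\lambda=P-i\omega$. Suppose that $H$ extends near $(0,w_0)$, and that the $w$-polydisc of radius $\rho$ about $w_0$ lies in the chart. Expand $H=\sum_\mu a_\mu(\lambda)(w-w_0)^\mu$. On a small disc about $\lambda=0$, the functions $|\mu|^{-1}\log\|a_\mu\|$ are subharmonic and uniformly bounded above. Their upper limit is at most $-\log\rho$ wherever $\Re\lambda\ne0$, hence almost everywhere.

Let $\rho'<\rho$. The mean value inequality and Fatou's lemma give $\|a_\mu\|\le\rho'^{-|\mu|}$ for large $|\mu|$, uniformly near $\lambda=0$. So $H$ extends near $(0,w)$ for all $w$ in the polydisc of radius $\rho$. The set of points of extension is therefore closed, as well as open, in $\Sigma$.
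\end{proof}

\begin{lemma}[level sets reach the real frequencies]\label{L:geom}
Let $A\ge1$. If $\omega\in\R\setminus\{0\}$, every component of $\cT_A\cap\{P=i\omega\}$ meets $i\R^4$. The sets $\cT_A\cap\{\zeta_1=0\}\setminus\cQ$ and $\cT_A\cap\cQ\setminus\{\zeta_1=0\}$ are connected.
\end{lemma}

\begin{proof}
Let $\zeta\in\cT_A$ satisfy $P(\zeta)=i\omega\ne0$. Write $\zeta'=e^{i\vartheta}(\mathbf p+i\mathbf q)$, where $\mathbf p\perp\mathbf q$ are real and $|\mathbf p|\ge|\mathbf q|$. Shrink $\mathbf q$ to zero while keeping $|\mathbf p|^2-|\mathbf q|^2$ fixed. This preserves $P$ and does not increase $|\Re\zeta'|$. So we may assume that $\zeta'$ is a complex multiple of a real unit vector $\mathbf e$.

Put $\zeta_1=\frac12(s_1+s_2)$ and $\zeta'=\frac{\sqrt3}2(s_1-s_2)\mathbf e$. This is the symmetrizing change of variables of \cite{GH}. The conditions $P=i\omega$ and $\zeta\in\cT_A$ become
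$$
p(s_1)+p(s_2)=2i\omega,\qquad m\defeq|\Re s_1|+|\Re s_2|<2A,\qquad\text{where }p(s)=s^3-s .
$$
The critical values of $p$ are real, so the equation defines a smooth algebraic curve. Let $\mathcal D$ be the component of $\{m<2A\}$ on this curve which contains our point.

We claim that $\Re s_1$ or $\Re s_2$ vanishes somewhere on $\mathcal D$. If not, $m$ is harmonic on $\mathcal D$. Then $2A-m$, extended by zero outside $\mathcal D$, is a bounded subharmonic function on the curve. Each component of the curve is a compact Riemann surface with finitely many punctures, so this function is locally constant. Thus $\mathcal D$ is a whole component. That is impossible, since $s_1$ takes every complex value on each component.

We may therefore start from a point with $\Re s_2=0$. There $\Re p(s_1)=0$. Either $\Re s_1=0$, and we are done, or $(\Re s_1)^2=1+3(\Im s_1)^2$. In the second case, slide $s_1$ along this hyperbola to $\pm1$. Since $p$ is a homeomorphism of $i\R$, we can keep $s_2$ imaginary, and then $m$ decreases.

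Next move $s_1$ along the real axis to $0$. The value $p(s_2)=2i\omega-p(s_1)$ is never real, so $s_2$ continues along the path and $\Im s_2\ne0$. We have $|\Re p(s_2)|\le\frac2{3\sqrt3}$, whereas $|\Re s_2|=\frac1{\sqrt3}$ would give
$$|\Re p(s_2)|=\tfrac1{\sqrt3}\big(\tfrac23+3(\Im s_2)^2\big)>\tfrac2{3\sqrt3}.$$
Hence $|\Re s_2|<\frac1{\sqrt3}$ and $m<2$ along the path. At its end $\Re p(s_2)=0$, which forces $\Re s_2=0$. We have reached $i\R^4$.

Finally, the points of $\cQ$ are the $\alpha+ik$ with $\alpha\perp k$ and $|\alpha|^2-|k|^2=1$. Shrinking $k$ joins each point of $\cT_A\cap\cQ$ to $S^3\cap K_A$, which is connected. The set $\cT_A\cap\{\zeta_1=0\}$ is convex. A connected complex manifold remains connected when a proper analytic subset is removed.
\end{proof}

\begin{corollary}\label{C:ext}
If $g\in\cX_\gamma(A)$ and \eqref{E:F} holds with $A'\ge1$, then every point of $\cT_{A'}\setminus\cQ$ is regular. If in addition one point of $\cT_{A'}\cap\cQ$ is regular, then all of $\cT_{A'}$ is.
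\end{corollary}

\begin{proof}
The points of $i\R^4\subset\cT_A$ are regular. On $\{\Re P=0\}$, the differential $dP$ vanishes only on $\cQ\cap\{\zeta_1=0\}$. Apply Lemmas \ref{L:hart} and \ref{L:geom} away from that set. It has codimension two, so it is removable.
\end{proof}

To return to physical space we use the double cone $\Gamma=\{|\alpha|<2|\alpha_1|\}$. The convex hull of $K_A\cap\Gamma$ is $K_A$. Moreover
\begin{equation}\label{E:ReP}
-\operatorname{sgn}(\alpha_1)\Re P(\alpha+ik)\ge(2|\alpha_1|-|\alpha|)|k|^2+|\alpha_1|(1-|\alpha|^2).
\end{equation}

\begin{lemma}[regularity gives decay]\label{L:rec}
Let $g\in\cX_\gamma(A)$ and $A<A'\le A+b$. If every point of $(K_{A'}\cap\Gamma)+i\R^4$ is regular, then $g\in\cX_\gamma(A')$.
\end{lemma}

\begin{proof}
Let $\alpha$ range over a compact subset of $K_{A'}\cap\Gamma$. By Lemma \ref{L:mon} and the embedding $L^{8/5}\subset H^{-1/2}$, we have $\|e^{\alpha\cdot\bx}F\|_{H^{-1/2}}\in\cF_\gamma$. By \eqref{E:ReP}, $|\Re P|\gtrsim|k|^2$ for $|k|\ge k_0$. So \eqref{E:rep} gives
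$$
\|\tilde g(t,\alpha+ik)\|_{L^2(|k|\ge k_0)}\lesssim\int_\R|s|^{-3/4}e^{-c|s|}\,\|e^{\alpha\cdot\bx}F(t-s)\|_{H^{-1/2}}\,ds .
$$
The right side lies in $\cF_\gamma$. For $|k|\le k_0$, regularity and compactness give a bound in $\cF_\gamma$.

Each half of $K_{A'}\cap\Gamma$ is convex and meets $K_A$. A holomorphic function on a tube whose slices are locally uniformly bounded in $L^2$ is the Laplace transform of a single function \cite[Ch.~III, \S2]{SW}. Here that function must be $g(t)$. Thus $\|e^{\alpha\cdot\bx}g\|_{L^2}\in\cF_\gamma$ for $\alpha\in K_{A'}\cap\Gamma$, and by H\"older's inequality for all $\alpha$ in the convex hull.
\end{proof}

\section{Control of the drift via the sign of $v^2$}\label{S:pole}

By \eqref{E:ReP}, $\Re P\ne0$ on $(K_{1/2}\cap\Gamma)+i\R^4$. Repeated use of Lemma \ref{L:rec} therefore gives $v\in\cX_\gamma(\frac12)$. Then $F=v^2$ satisfies \eqref{E:F} with $A'=1$. By Corollary \ref{C:ext}, whenever \eqref{E:gamma} holds,
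\begin{equation}\label{E:ext}
v\in\cX_\gamma(\tfrac12)\quad\text{and}\quad\tilde v\text{ is holomorphic on }\cT_1\setminus\cQ .
\end{equation}
For the moment we know this with $\gamma=1$.

\begin{lemma}[the pole is simple]\label{L:pole}
For each $t$, the function $P\tilde v(t,\cdot)$ extends holomorphically to $\cT_1$.
\end{lemma}

\begin{proof}
Let $|\alpha'|=\frac85$, and let $T$ be large. By \eqref{E:ext}, $\tilde v(0,\cdot)$ is uniformly bounded at the real points $(\pm1/T,\alpha')$. At these points $0<\pm P\le2/T$, and the integrand in \eqref{E:rep} is nonnegative. Therefore
$$
\int_0^T\!\!\int e^{\pm x/T+\alpha'\cdot y}\,v^2(\pm t)\,d\bx\,dt\lesssim T .
$$
By convexity, $e^{\frac{15}{16}\alpha'\cdot y}\le e^{\pm x/T+\alpha'\cdot y}+e^{15|x|/T}$. Since $\int e^{|x|/2}v^2\lesssim e^{|t|}$, H\"older's inequality gives $\int e^{15|x|/T}v^2\lesssim1$ for $|t|\le T$. It follows that
$$
\int_{-T}^T\int e^{\alpha'\cdot y}v^2\,d\bx\,dt\lesssim T\qquad\text{for all }|\alpha'|\le\tfrac32,\ T\ge1 .
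$$
Insert this in \eqref{E:rep}. For $\zeta$ near $\zeta^0=(i,\sqrt2,0,0)\in\cQ$ we obtain
\begin{equation}\label{E:pb}
|\tilde v(t,\zeta)|\le C_t/|\Re P(\zeta)|\qquad\text{provided that }\Re\zeta_1=0 .
\end{equation}

Use $(P,\zeta_1,\zeta_3,\zeta_4)$ as coordinates near $\zeta^0$, and expand $\tilde v(t,\cdot)=\sum_{j\in\mathbb Z}a_j(\zeta_1,\zeta_3,\zeta_4)P^j$. On the circle $|P|=\rho$ we have $|P^2+\rho^2|=2\rho|\Re P|$. For imaginary $\zeta_1$, \eqref{E:pb} and Cauchy's estimate applied to $(P^2+\rho^2)\tilde v$ thus give
$$|a_{j-2}+\rho^2a_j|\le2C_t\,\rho^{1-j}.$$
Letting $\rho\to0$, we find $a_j=0$ for $j\le-2$ when $\zeta_1$ is imaginary. By analyticity this holds for all $\zeta_1$. So $P\tilde v(t,\cdot)$ extends near $\zeta^0$. Lemmas \ref{L:hart} and \ref{L:geom} spread the extension along $\cQ$, as in Corollary \ref{C:ext}.
\end{proof}

\begin{lemma}[logarithmic drift]\label{L:log}
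We have $L(t)\lesssim\log(2+|t|)$.
\end{lemma}

\begin{proof}
Let $\mathbf n$ be one of the sixteen vectors $\frac12(\pm1,\pm1,\pm1,\pm1)$. For large $T$, choose $s$ near $1$ with $P(s\mathbf n)=\pm1/T$. By Lemma \ref{L:pole}, $|\tilde v(0,s\mathbf n)|\lesssim T$. Positivity in \eqref{E:rep} gives
$$\int_0^T\!\!\int e^{s\mathbf n\cdot\bx}v^2(\pm t)\,d\bx\,dt\lesssim T.$$
Now $e^{\mathbf n\cdot\bx/2}\le1+e^{s\mathbf n\cdot\bx}$ and $\max_{\mathbf n}\mathbf n\cdot\bx\ge\frac12|\bx|$. Hence $\int_{-T}^T\int e^{|\bx|/4}v^2\lesssim T$.

So each unit subinterval of $[-T,T]$ contains a time at which the mass in $|\bx|\ge8\log T$ is $O(1/T)$. By \eqref{E:mass} with a cutoff at scale $\log T$, the mass in $|\bx|\ge16\log T$ is $O(1/\log T)$ for all $|t|\le T$.
\end{proof}

Thus \eqref{E:gamma}, Lemma \ref{L:mon} and \eqref{E:ext} hold with $\gamma=\frac1{16}$. From now on $g=v(\cdot+\tau)-v$ and $W=v(\cdot+\tau)+v$.

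\begin{corollary}[superexponential decay of differences]\label{C:super}
We have $g\in\cX_{1/16}(A)$ for every $A$.
\end{corollary}

\begin{proof}
On $\cT_1\setminus\cQ$, the equation \eqref{E:ode} gives
$$
\tilde g(t)=(e^{\tau P}-1)\,\tilde v(t)+\zeta_1\int_0^\tau e^{(\tau-s)P}\,\widetilde{v^2}(t+s)\,ds .
$$
By Lemma \ref{L:pole}, this extends to $\cT_1$ for each fixed $t$. So the negative Laurent coefficients of the $\cF_{1/16}$-valued function $\tilde g$ along $\cQ$ vanish, and all of $\cT_1$ is regular. Starting from \eqref{E:ext}, Lemma \ref{L:rec} gives $g\in\cX_{1/16}(1)$.

If $g\in\cX_{1/16}(A)$ with $A\ge1$, then $\cT_{A+b}$ is regular by Corollary \ref{C:ext}. Hence $g\in\cX_{1/16}(A+b)$ by Lemma \ref{L:rec}. Iterate.
\end{proof}

\section{The Carleman estimate,\\ completion of the proof of Proposition \ref{P:liou}}\label{S:carl}

\begin{lemma}[Carleman estimate]\label{L:carl}
Suppose that
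$$h_t+\partial_x(\Delta h-h)=f_0+\partial_xf_1+\partial_x^2f_2\quad\text{on }\R^{1+4},$$
and that $e^{A|x|}h\in L^2$ and $e^{A|x|}f_m\in L^2_{t,x}H_y^{m-2}$ for all $A$. Let $\phi(x)$ be convex, with $\phi'$ and $\phi''$ bounded. Then, with an absolute constant,
$$
\iint\phi''e^{2\phi}\|h\|_{L^2_y}^2\,dx\,dt\lesssim\sum_{m=0}^2\iint e^{2\phi}\|f_m\|_{H_y^{m-2}}^2\,dx\,dt .
$$
\end{lemma}

\begin{proof}
Take the Fourier transform in $(t,y)$. The operator becomes $q(\partial_x)$, where $q(s)=s^3-\la\eta\ra^2s+i\omega$. Its roots $s_j$ are
$$i\xi\qquad\text{and}\qquad-\tfrac i2\xi\pm\big(\la\eta\ra^2+\tfrac34\xi^2\big)^{1/2},$$
where $\xi$ is the real solution of $\xi^3+\la\eta\ra^2\xi=\omega$. They have size $O(\la\eta\ra+|\xi|)$, and their mutual distances are comparable to $\la\eta\ra+|\xi|$. Put
$$
G_j=\frac1{q'(s_j)}\sum_{m=0}^2s_j^m\hat f_m,\qquad\text{so that}\quad|G_j|\lesssim\sum_{m=0}^2\la\eta\ra^{m-2}|\hat f_m| .
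$$
For almost every $(\omega,\eta)$ we may test the equation against $e^{-s_jx}$, which gives $\int e^{-s_jx}G_j\,dx=0$. Hence $h_j'-s_jh_j=G_j$ has a solution which decays faster than any exponential as $x\to\pm\infty$. By partial fractions, $\hat h=h_1+h_2+h_3$.

For $k=e^{\phi-ix\Im s_j}h_j$, an integration by parts gives
$$
\int e^{2\phi}|G_j|^2=\int|k'-(\phi'+\Re s_j)k|^2\ge\int\phi''|k|^2 .
$$
Sum over $j$ and apply Plancherel's theorem.
\end{proof}

\begin{proof}[Proof of Prop.~\ref{P:liou}]
Put $\varphi=(1+t^2+x^2)^{1/8}$ and $h=e^{-\varphi}g$. By Corollary \ref{C:super}, $e^{A|x|}h\in L^2(\R^{1+4})$ for all $A$. Conjugating \eqref{E:g}, we obtain the equation of Lemma \ref{L:carl} with
$$
f_0=b_0h+\varphi_x(1-\Delta_y)h-\varphi_xWh,\qquad f_1=b_1h-Wh,\qquad f_2=b_2h .
$$
Here the $b_m(t,x)$ are polynomials without constant term in the derivatives of $\varphi$. Thus $|b_m|+|\varphi_x|\lesssim\la x\ra^{-3/4}$.

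Since $L^{6/5}(\R^3)\subset H^{-1}(\R^3)$, we have $\|Wh\|_{H^{-1}_y}\lesssim\|W\|_{L^3_y}\|h\|_{L^2_y}$. Integrating $\partial_x|W|^3$ from infinity and using Lemma \ref{L:mon},
$$
\|W(t,x)\|_{L^3_y}^3\lesssim\|W(t)\|^2_{L^4(|x'|\ge|x|)}\lesssim\min\big(1,e^{|t|^{1/16}-4b|x|}\big).
$$
Let $\mathcal E=\{2b|x|\le|t|^{1/16}\}$. Lemma \ref{L:carl} now gives a constant $C_0$, independent of $\phi$, such that
$$
\int\big(\phi''-C_0\la x\ra^{-3/2}\big)e^{2\phi}h^2\le C_0\int_{\mathcal E}e^{2\phi}h^2 .
$$
Choose $\phi$ even, with $\phi(0)=0$ and $\phi''=C_0\la x\ra^{-3/2}+2C_0\mathbf 1_{|x|\le R}$. As $R\to\infty$, $\phi$ increases to a function $\phi_\infty\lesssim x^2$. By monotone convergence,
$$
2\int e^{2\phi_\infty}h^2\le\int_{\mathcal E}e^{2\phi_\infty}h^2 .
$$
The right side is finite, because $\phi_\infty\lesssim|t|^{1/8}$ on $\mathcal E$, while $\varphi\ge|t|^{1/4}$. Hence $h=0$.

Since $\tau$ was arbitrary, $v$ is independent of $t$. By \eqref{E:mov} it solves $-\Delta v+v=v^2$, so it is a translate of $Q$.
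\end{proof}

This completes the proofs of Corollary \ref{C:coh} and Theorem \ref{T:main}.

\section{No energy travels to the right, proof of Theorem \ref{T:res}}\label{S:res}

We return to the original frame. Let $u\ne0$ be a solution with values in $\cB$ for $t\ge0$. In this section $\psi$ denotes any smooth nondecreasing function which vanishes on $(-\infty,0]$ and equals $1$ near $+\infty$.

\begin{lemma}[energy on the right]\label{L:right}
We have $\limsup_{T\to\infty}\int\psi(x/T)\,e(u(T))\,d\bx\le0$.
\end{lemma}

\begin{proof}
We first show that a coherent $H^2$ solution $v$ satisfies
\begin{equation}\label{E:Dpos}
\limsup_{T\to\infty}\frac1T\int_0^TD(v(t))\,dt\ge0 .
\end{equation}
Let $c$ be its speed. Take $\chi_0\in C_c^\infty(\R)$ with $0\le\chi_0\le1$ and $\chi_0=1$ on $[-|c|-1,|c|+1]$. Use the equality \eqref{E:flux} on $[0,T]$, with $\chi=T^{-1}\chi_0(x/T)$ and $\phi(0)=0$. Let $T\to\infty$ along a sequence for which $v(T)$ is precompact modulo translations. By \eqref{E:loc}, the translations are $cTe_1+o(T)$. Therefore
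$$
\frac1T\int_0^T\!\!\int\chi_0(x/T)\,G_D(\tau_\bx v)\,d\bx\,dt\to-cE(v),
$$
and $-cE(v)\ge0$ by Corollary \ref{C:coh}. With $1-\chi_0$ in place of $\chi_0$, the same integral is at least $-o(1)$, by \eqref{E:coer} and \eqref{E:loc}. This proves \eqref{E:Dpos}.

Now let $T_k\to\infty$ and apply Lemma \ref{L:avg} with $u_k=u$ and $\chi=\psi'$. Since $\int\psi(x/T_k)e(u(0))\to0$, the inequality \eqref{E:flux} gives
$$
\int\psi(x/T_k)\,e(u(T_k))\,d\bx\le-\fm_k(G_D)+o(1).
$$
In particular $\nu(D)\le\liminf\fm_k(G_D)<\infty$. By \eqref{E:coer}, $D\in L^1(\nu)$, and $\nu$-almost every $f$ lies in $H^2$. Birkhoff's theorem and \eqref{E:Dpos} give $\nu(D)\ge0$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:res}]
Let $\mathcal Z$ consist of $0$ and of those translates of the $Q_c$ which lie in $\cB$. It is closed in $\cB$. Let $T_k\to\infty$ and apply Lemma \ref{L:avg} with $u_k=u$ and $\chi=\psi$. We have
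$$
\fm_k(G_E)=\int_0^1\!\!\int\psi(x/T_k)\,e(u(sT_k))\,d\bx\,ds+o(1).
$$
By Lemma \ref{L:right}, applied to $\psi(s\,\cdot)$, and Fatou's lemma, we obtain $\nu(E)\le0$. Corollary \ref{C:coh} then shows that $\nu$ is carried by $\mathcal Z$.

Fix a metric on $\cB$ and put
$$
G_j=\big(\operatorname{dist}(\cdot,\mathcal Z)-\tfrac1j\big)_+,\qquad m_j(t)=\int_{x>t/j}G_j(\tau_\bx u(t))\,d\bx .
$$
Then $\fm_k(G_j)\to\nu(\overline{G_j})=0$. Each $m_j$ is bounded, by \eqref{E:Gbar}. Since $T_k$ and $\psi$ were arbitrary, $\frac1T\int_0^Tm_j\to0$. A diagonal argument gives a set $\mathcal G$ of density one along which every $m_j$ tends to zero.

Let $t_k\in\mathcal G$ tend to infinity. Suppose that $\tau_{\bx_k}u(t_k)\rightharpoonup f$ with $x_k\ge\frac14\beta t_k$. Fatou's lemma gives $\overline{G_j}(f)=0$ for all large $j$, so $f\in\mathcal Z$.

Extract nonzero limits of this kind one after another, with mutually diverging centers. Each has mass $M(Q)$, so the process stops after $n\le M(u)/M(Q)$ steps. The remainder
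$$r_k=u(t_k)-\sum_{j=1}^nQ_{c_j}(\cdot-\bx_{j,k})$$
then satisfies $\tau_{\bx_{j,k}}r_k\rightharpoonup0$ and $\sup_{x\ge\beta t_k/4}G_M(\tau_\bx r_k)\to0$.

Choose $\psi$ equal to $0$ on $(-\infty,\beta/2]$ and to $1$ on $[\beta,\infty)$. By \eqref{E:GN}, $\int\psi(x/t_k)|r_k|^3\to0$. Expanding the energy and using $E(Q_c)=0$, we find
$$
\frac12\int\psi(x/t_k)\,|\nabla r_k|^2\,d\bx=\int\psi(x/t_k)\,e(u(t_k))\,d\bx+o(1).
$$
By Lemma \ref{L:right}, the left side tends to zero.
\end{proof}

\end{document}
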